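# Measures of maximal entropy for $p$-adic rational maps without upper semi-continuity of entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture of Favre and Rivera-Letelier predicts, among other things, that every non-Archimedean rational map has a measure of maximal entropy on the Berkovich projective line. This was known for tame maps and for maps whose equilibrium measure is carried by classical points. We prove it for every rational map over $\mathbb C_p$, and for every rational map in characteristic zero whose Julia set contains a classical point. The entropy map need not be upper semi-continuous, but we show that no entropy is lost along a maximizing sequence. We also prove Rokhlin's formula for all invariant measures on the Julia set, answering a question of Favre and Rivera-Letelier from 2010. The main tool is a family of subsystems that convert local degree into entropy, modeled on a construction of Li and Shi for expanding Thurston maps.

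## 1. Introduction

A complex rational map of degree $d\ge2$ has topological entropy $\log d$, and its equilibrium measure is the only invariant measure with this entropy [Gr03, Ly83, FLM83, Ma83]. Over a non-Archimedean field, the natural phase space of a rational map $R$ is the Berkovich projective line. Favre and Rivera-Letelier [FR10] constructed an equilibrium measure $\mu_{\rm eq}$ there. They found that the topological entropy can be less than $\log d$, and that $\mu_{\rm eq}$ can fail to maximize entropy. In [FR26] they conjectured that a measure of maximal entropy nevertheless exists, is unique, and describes the distribution of repelling periodic points; see [Bo26, Conjecture 2].

Existence was known in two situations. If $\mu_{\rm eq}$ is carried by classical points, then it has maximal entropy [FR10, Théorème D]. This covers the maps with positive Lyapunov exponent, for which the whole conjecture has been proved [FR26, Bo26]. Tame maps are covered by [FR26, Théorème C]. For the remaining maps, which are wildly ramified, the entropy had been computed in examples such as [BB+17], but the existence question was open in general.

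Compactness alone does not produce a maximizing measure. Li and Shi [LS24] showed that the tiles around a periodic critical point of an expanding Thurston map form subsystems of definite entropy whose measures converge to the periodic orbit. The same happens here. Take $R(z)=z^2+az^3$ with $0<|a|<1$, in residue characteristic different from $2$. The disc $|z+1/a|\le1$ has $2^n$ preimage discs under $R^n$ on the circle $|z|=|a|^{-2^{-n}}$, and its image under $R$ covers all of them. This gives invariant measures of entropy $\frac n{n+1}\log2$ that converge to the Dirac mass at the Gauss point.

In this paper we use subsystems of this kind to show that such a loss cannot occur at maximal entropy.

### 1.1. Main results

Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. Let $R\in K(z)$ have degree $d\ge2$ and Berkovich Julia set $J$. Write $\mathcal M$ for the set of invariant Borel probability measures on $J$, with the weak$^*$ topology.

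*Existence of measures of maximal entropy.*

**Theorem 1.1.** *Suppose that $K$ has characteristic zero and that one of the following holds:*

(a) *$K\supseteq\mathbb C_p$ and the coefficients of $R$ lie in $\mathbb C_p$;*

(b) *$J$ contains a classical point.*

*If $\mu_k\in\mathcal M$, $\mu_k\to\mu$, and $h_{\mu_k}(R)\to h_{\rm top}(R)$, then $h_\mu(R)=h_{\rm top}(R)$. In particular, $R$ has an ergodic measure of maximal entropy.*

This settles the existence assertion of the conjecture over $\mathbb C_p$, with no condition on the map. We make no claim about uniqueness or about periodic points. Existence remains open in general in positive characteristic, and over larger fields when $J$ has no classical point.

*Rokhlin's formula.* For $\mu\in\mathcal M$, let $\pi_\mu(x)$ be the conditional probability of the point $x$ given $R(x)$. Write $\deg(x)$ for the local degree of $R$ at $x$.

**Theorem 1.2.** *In any characteristic, $h_\mu(R)=-\int\log\pi_\mu\,d\mu$ for each $\mu\in\mathcal M$. In particular,*
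$$h_{\mu_{\rm eq}}(R)=\log d-\int\log\deg\,d\mu_{\rm eq}.$$

The inequality $\ge$ in the last formula is part of [FR10, Théorème D]. Question 2 of [FR10] asks whether equality always holds.

### 1.2. Strategy and organization

By Theorem 1.2, entropy plus mean logarithmic local degree is upper semi-continuous. So any entropy lost in a limit reappears as local degree. We keep track of the hyperbolic depth of points along a maximizing sequence and split the limit into two parts.

At finite depth, only the separable part of the local degree can absorb entropy. We extend the subsystems of [LS24] from a periodic point to typical backward orbits of an ergodic measure. The time at which an orbit enters such a subsystem can be read from its local degrees. Concatenation therefore yields strictly more entropy than could have been absorbed. Comparing the entropy that can escape with the topological entropy is a familiar strategy; see [Bu97, ITV22].

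At infinite depth the whole degree can absorb entropy, but the limit has non-negative mean Lyapunov exponent. We treat this constraint with a version of Bowen's concatenation argument [Bow74]. Exceptional cycles are handled by a change of weight taken from Makarov and Smirnov [MS00].

Sections 2 to 4 fix notation, background and assumptions. Section 5 proves Theorem 1.2. Sections 6 and 7 treat finite and infinite depth. Section 8 proves Theorem 1.1.

## 2. Notation

Let $\mathsf P$ be the Berkovich projective line, and let $\mathbb H=\mathsf P\setminus\mathbb P^1(K)$ with hyperbolic distance $\rho$. Lengths refer to $\rho$. We write $[x,y]$ for the arc joining $x$ and $y$, $\zeta(a,r)$ for the point given by the disc $|z-a|\le r$, and $\operatorname{diam}$ for the affine diameter.

The components of $\mathsf P\setminus\{x\}$ are called *directions* at $x$, or *open discs* with boundary $x$. For $x\in\mathbb H$, let $B(x)$ be the complement of the direction containing $\infty$. Two sets of this form are nested or disjoint.

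The *depth* $t(x)=\rho(x,\zeta(0,1))\in[0,\infty]$ is lower semi-continuous. For classical $a$, the chordal distance $\kappa(\cdot,a)$ extends continuously to $\mathsf P$, and $e^{-t}\le\kappa(\cdot,a)\le1$. The spherical derivative is $\|R'\|$.

A *path* is a sequence $(x_0,\dots,x_n)$ with $R(x_j)=x_{j-1}$. Along a path we put $S_jg=\sum_{i=1}^jg(x_i)$. We abbreviate $h=h_{\rm top}(R)$ and $h_\mu=h_\mu(R)$.

We use the following standard fact without comment. If $\mu$ is invariant, $u$ is finite and measurable, and $u-u\circ R$ has integrable positive part, then $\int(u-u\circ R)\,d\mu=0$.

## 3. Preliminaries

### 3.1. Rational maps

The following facts can be found in [BR10, Chapters 9 and 10] and [FR10].

**(P1)** The function $\deg$ is upper semi-continuous and multiplicative under composition, and its sum over each fiber is $d$. If $f$ is continuous, so is $x\mapsto\sum_{R(y)=x}\deg(y)f(y)$. The dual operator on measures is $R^*$.

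**(P2)** Each direction at $x$ begins with an open segment on which $\deg$ is constant, $R$ is injective, and $R$ multiplies lengths by that constant. These constants add up to $\deg(x)$ over the directions with a given image. The preimage of an arc consists of finitely many such segments and their endpoints. In particular, $R$ is $d$-Lipschitz for $\rho$.

**(P3)** The set $J$ is compact and totally invariant, and $h=h_{\rm top}(R|_J)$. If an open set $U$ meets $J$, then $R^n(U)\supseteq J$ for all large $n$. The measure $\mu_{\rm eq}$ is the only probability measure on $J$ with $R^*\mu=d\cdot\mu$. It is ergodic, and it integrates $\log|f|$ for each non-zero $f\in K(z)$.

By (P3), $J$ is the closure of a countable backward orbit. Hence countably many open discs separate its points, and $J$ is metrizable.

### 3.2. Local degrees near a point

Write $R=F/G$ in lowest terms, and expand
$$R(z+u)-R(z)=\frac{\sum_{k=1}^dA_k(z)u^k}{G(z)G(z+u)}.$$
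Only indices with $A_k\ne0$ are used below. Fix a finite set $E\subset\mathbb P^1(K)$ containing $\infty$ and the zeros of $G$ and of the $A_k$. An open disc disjoint from $E$ is called *free*. For $x\in\mathbb H$, put
$$c_k(x)=\log\big(|A_k/G^2|(x)\operatorname{diam}(x)^k\big),\qquad a_k=\max_lc_l-c_k,$$
$$f_x(\ell)=\min_k\big(a_k(x)+k\ell\big),\qquad \iota(x)=\min\{k:a_k(x)=0\}.$$
The functions $a_k\ge0$ are Lipschitz for $\rho$. The function $f_x$ is an additive form of Temkin's profile function [Te17], and $\iota$ plays the role of the inseparable degree.

On a free disc with boundary $x$, the absolute values of $G$ and the $A_k$ are constant. So the Newton polygon shows, for $y\in\mathbb H$ in this disc, that $R(B(y))=B(R(y))$ and
$$\rho(R(x),R(y))=f_x(\rho(x,y)).\tag{3.1}$$
Moreover, $\deg(y)$ is the largest index attaining this minimum, and $\iota(y)$ is the smallest. Thus, within one free disc, $\deg\le\iota(x)$, the function $\operatorname{diam}\circ R$ is a strictly increasing function of $\operatorname{diam}$, and
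$$\operatorname{diam}(y')<\operatorname{diam}(y)\ \Longrightarrow\ \deg(y')\le\iota(y).\tag{3.2}$$
Every type II point bounds a free disc. By continuity, $\log\operatorname{diam}R=\max_kc_k$ on all of $\mathbb H$.

For $x\in\mathbb H$, define the *overlap* $\omega(x,y)$ as the length of $[x,y]\cap\bigcup_{e\in E}[x,e]$.

**Lemma 3.1.** *There is $C_0\ge1$ such that the following hold for $x,y\in\mathbb H$, with $\ell=\rho(x,y)$ and $\omega=\omega(x,y)$.*

(i) *$\iota(x)\le\deg(x)$. For fixed $x$ and small $\ell$, $\iota(y)\ge\iota(x)$.*

(ii) *$|\rho(R(x),R(y))-f_x(\ell)|\le C_0\omega$.*

(iii) *If $\ell>C_0\omega$, then $y$ lies in a free disc and $\deg\le\iota(x)$ on $B(y)$.*

(iv) *In characteristic zero, $a_1\le C_0$, and $\deg(y)=1$ if $\ell>\omega+C_0$.*

*Proof.* The second claim of (i) follows from the continuity of the $a_k$. The first follows from (P2) at type II points, and in general by approximation and (P1).

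Let $x'\in[x,y]$ be at distance $\omega$ from $x$. If $y\neq x'$, then $y$ lies in a free disc with boundary $x'$. Now (ii) follows from (3.1) at $x'$ and the Lipschitz bounds. If $C$ is a Lipschitz constant for the $a_k$, then $a_{\iota(x)}(x')\le C\omega$. So no index larger than $\iota(x)$ attains $f_{x'}(\ell')$ when $\ell'>C\omega$. This gives (iii).

For (iv), expand $R$ in a power series on a free disc with boundary a type II point $x$. The term of order $\iota(x)$ has norm $\operatorname{diam}R(x)$, and $|R'|$ is constant on the disc. Cauchy's estimate gives $a_1(x)\le-\log|\iota(x)|\le-\log|d!|$. This bound extends to $\mathbb H$ by continuity, and the last claim follows from it. ∎

### 3.3. Lifts of arcs

Let $\gamma$ be an arc. By (P2), we can choose $d$ arcs, with repetitions allowed, each mapped homeomorphically onto $\gamma$, so that every $z\in R^{-1}(\gamma)$ lies on exactly $\deg(z)$ of them. Iterating gives $d^n$ *lifts* of $\gamma$ under $R^n$, and each $z\in R^{-n}(\gamma)$ lies on exactly $\deg_{R^n}(z)$ of them. In particular, each component of the preimage of a connected set maps onto that set.

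For a path $(x_0,\dots,x_n)$ in $\mathbb H$, put
$$\Delta_j=\prod_{i=1}^j\deg(x_i),\qquad\Theta_j=\prod_{i=1}^j\iota(x_i).$$
The *lifts of $\gamma=[x_0,y]$ along the path* are the $\Delta_n$ lifts that start at $x_n$. The image of such a lift at level $j$ is an arc $\gamma_j$ starting at $x_j$. If the lift is chosen uniformly, then $\gamma_j$ is uniform among the $\Delta_j$ lifts starting at $x_j$.

**Lemma 3.2.** *For each $e\in\mathsf P$, the mean length of $\gamma_j\cap[x_j,e]$ is at most $\lambda/\Delta_j$, where $\lambda$ is the length of $\gamma\cap R^j([x_j,e])$.*

*Proof.* All these intersections are initial segments of $[x_j,e]$. Let $I$ be the longest. The sum of their lengths is at most $\int_I\deg_{R^j}d\rho$. Since $R^j$ is injective on $I$, this integral is the length of $R^j(I)$. ∎

## 4. The Assumptions

From Section 6 on we assume (1) below, and we indicate when (2) or (3) is used.

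**Assumptions.**

(1) $K$ has characteristic zero and $J$ is not a single point.

(2) $J$ contains a classical point.

(3) The coefficients of $R$ lie in a finite extension of $\mathbb Q_p$, and $t$ is bounded on $J$.

Theorem 1.1 is trivial when $J$ is a point. The next lemma reduces it to the cases (2) and (3).

**Lemma 4.1.** *Suppose that $R\in\mathbb C_p(z)$ and $J\subset\mathbb H$. Then some rational map satisfying (3) has Julia set $J$ and agrees with $R$ on $J$.*

*Proof.* We have $t\circ R\le d\,t+C$ for a constant $C$. If $t$ were unbounded on $J$, then by (P3) each open set $\{t>T\}$ would be dense in $J$. Baire's theorem would then give a classical point in $J$. So $t\le T$ on $J$ for some $T$.

Choose $\widetilde R$ of degree $d$, with algebraic coefficients, such that $\sup_z\kappa(R(z),\widetilde R(z))<e^{-T}$. By the ultrametric inequality, $R(x)=\widetilde R(x)$ whenever either of these points has depth at most $T$. So the two maps have the same preimages of each point of $J$. The Julia set of $\widetilde R$ lies in the closure of any backward orbit in $\mathbb H$, hence in $J$. It is backward invariant under $R$, so it equals $J$ by (P3). ∎

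## 5. Rokhlin's formula

For $\mu\in\mathcal M$, let $\hat\mu$ be the natural extension to the space of orbits $(x_j)_{j\in\mathbb Z}$ with $R(x_j)=x_{j-1}$. Let $\sigma$ be the shift $(x_j)\mapsto(x_{j+1})$. Given $x_0$, a path $(x_0,\dots,x_n)$ has probability $\prod_{j=1}^n\pi_\mu(x_j)$. We call the path *admissible* if this is positive. For almost every $x_0$, all admissible paths stay in any prescribed set of full measure.

The counting in the next proof goes back to the theory of piecewise monotone maps [MSz80].

*Proof of Theorem 1.2.* Put $H=-\int\log\pi_\mu\,d\mu$, and let $\mathcal B$ be the Borel $\sigma$-algebra. Take an increasing sequence of partitions, each generated by finitely many open discs, that separates the points of $J$. Along this sequence $H_\mu(\mathcal Q\mid R^{-1}\mathcal B)$ increases to $H$. Hence $h_\mu\ge H$.

For the converse, fix $\varepsilon>0$. Call $x$ *separated* by a partition if its atom contains no other preimage of $R(x)$. Choose $\mathcal Q_0$ in the sequence that separates all points outside a set of measure $\varepsilon$. Let $\mathcal Q$ be any later partition that is so fine that $H_\mu(\mathcal Q_0\mid R^{-1}\mathcal Q)\le H+\varepsilon$.

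Regard the discs generating $\mathcal Q$ as directions, and push them forward by $R,\dots,R^n$. Together with the original discs, these generate a partition into $O(n)$ connected atoms, since each new disc splits at most one atom. If a connected set meets both a direction and its complement, then its image meets both the image direction and its complement. So, for $j\le n$, each component of the $R^j$-preimage of an atom lies in an atom of $\mathcal Q$.

Let $W_0$ be the atom containing $x_0$, and let $W_j$ be the component of $R^{-j}(W_0)$ containing $x_j$. Each of the at most $d$ components of $R^{-1}(W_{j-1})$ contains a preimage of $x_{j-1}$. If $x_j$ is separated by $\mathcal Q_0$, only one of these components lies in the $\mathcal Q_0$-atom of $x_j$. Since $W_{j-1}$ determines the $\mathcal Q$-atom of $x_{j-1}$, we get
$$H_{\hat\mu}(W_j\mid W_{j-1})\le H+\varepsilon+\varepsilon\log d.$$
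The component $W_n$ determines the $\mathcal Q$-atoms of $x_0,\dots,x_n$, and $H_{\hat\mu}(W_0)=O(\log n)$. Therefore $h_\mu(R,\mathcal Q)\le H+\varepsilon+\varepsilon\log d$, and so $h_\mu\le H$.

Finally, $\pi_{\mu_{\rm eq}}=\deg/d$ by (P3). ∎

Define
$$h^*(\mu)=h_\mu+\int\log\deg\,d\mu.$$

**Corollary 5.1.** *The function $h^*$ is upper semi-continuous on $\mathcal M$. It is at most $\log d$, with equality only at $\mu_{\rm eq}$.*

*Proof.* The density of $\mu$ with respect to $R^*\mu$ is $\pi_\mu/\deg$. So $\log d-h^*(\mu)$ is the relative entropy of $\mu$ with respect to $d^{-1}R^*\mu$. Relative entropy is jointly lower semi-continuous, and $R^*$ is continuous. The case of equality follows from (P3). ∎

**Lemma 5.2.** *Let $\mu\in\mathcal M$ be ergodic, let $g\in L^1(\mu)$, and put $P=h_\mu+\int g\,d\mu$. Suppose $\hat\mu(A)>0$. Define*
$$Z_n(x_0)=e^{-nP}\sum e^{S_ng},$$
*where the sum is over the admissible paths $(x_0,\dots,x_n)$ that extend to an orbit in $A\cap\sigma^{-n}A$.*

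(i) *For almost every orbit in $A$, $\sum_nZ_n(x_0)=\infty$.*

(ii) *There is $c>0$ such that, for each small $\varepsilon>0$, some $x_0$ satisfies $\sum_ne^{-n\varepsilon}Z_n(x_0)\ge c/\varepsilon$.*

*Proof.* The function $f=g-\log\pi_\mu-P$ has integral zero by Theorem 1.2, and
$$Z_n(x_0)\ge\mathbb E\big[e^{S_nf}\mathbf 1_{A\cap\sigma^{-n}A}\mid x_0\big].$$
By Atkinson's recurrence theorem [At76], almost every orbit in $A$ returns to $A$ at infinitely many times $n$ with $|S_nf|<1$. This gives (i).

Let $a=\hat\mu(A)$, and let $n_k$ be the $k$-th return time to $A$. By Kac's formula, the means of $n_k$ and $S_{n_k}f$ on $A$ are $k/a$ and $0$. Jensen's inequality gives
$$\int\sum_ne^{-n\varepsilon}Z_n\,d\mu\ge a\sum_{k\ge1}e^{-k\varepsilon/a},$$
and (ii) follows. ∎

## 6. Subsystems near an invariant measure

### 6.1. Counting preimages

Fix a point $b^*\in\mathbb H$ in the interior of an arc joining two points of $J$. Put $X_n=R^{-n}(b^*)$. By lifting this arc, we see that $X_n$ lies in the convex hull of $J$.

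**Lemma 6.1.** $\limsup_n\frac1n\log\#X_n\le h$.

*Proof.* Let $D$ be a direction at $b^*$ meeting $J$, and put $B_1=D\cup\{b^*\}$ and $B_2=\mathsf P\setminus D$. Each point of $X_n$ joins one component of $R^{-n}(B_1)$ to one component of $R^{-n}(B_2)$. The resulting graph is a forest, because $\mathsf P$ has no loops. So $\#X_n$ is at most the total number of these components.

Choose $n_0$ with $R^{n_0}(B_i\setminus\{b^*\})\supseteq J$ for $i=1,2$. Over each of the $k$ components of $R^{-n}(B_i)$ there is a component of $R^{-n-n_0}(B_i)$ that meets $B_i\setminus\{b^*\}$. At most one of these contains $b^*$, and the others lie in $B_i$. They are disjoint compact sets, each mapped onto $B_i$. Hence $k-1\le e^{(n+n_0)h}$. ∎

### 6.2. The entropy gap

In the rest of this section, $\mu\in\mathcal M$ is ergodic and carried by $\mathbb H$, and
$$4\alpha:=\int\log(\deg/\iota)\,d\mu>0.$$
Put $\beta=\int\log\iota\,d\mu$ and $h^{\rm sep}(\mu)=h_\mu+4\alpha$.

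**Definition 6.2.** An admissible path $(x_0,\dots,x_n)$ is *$c$-regular* if, for $0\le m\le n$,
$$\Theta_m\le c^{-1}e^{(\beta+\alpha)m},\qquad \min\{\Delta_m,\ \Delta_n/\Delta_{n-m}\}\ge c\,e^{(\beta+3\alpha)m}.$$
A lift of $[x_0,b]$ along a path, with images $[x_j,b_j]$, is *good* if for $1\le j\le n$ the point $b_j$ lies in a free disc and $\deg\le\iota(x_j)$ on $B(b_j)$.

The point $x_0$ is *accessible* if for each $c>0$ there is $b\in\mathbb H$ such that:

- $x_0\notin B(b)$, and $B(b)\setminus\{b\}$ meets $J$;
- along each $c$-regular path from $x_0$, at least half of the lifts of $[x_0,b]$ are good.

For a good lift, $B(b_j)$ is a component of $R^{-j}(B(b))$. These discs take the place of the tiles in [LS24].

**Proposition 6.3.** *If the accessible points do not form a $\mu$-null set, then $h^{\rm sep}(\mu)<h$.*

*Proof.* Let $A_c$ be the set of orbits such that, for all $m\ge0$, we have $\Theta_m\le c^{-1}e^{(\beta+\alpha)m}$, while both $\Delta_m$ and $\prod_{i=0}^{m-1}\deg(x_{-i})$ are at least $ce^{(\beta+3\alpha)m}$. These sets exhaust almost all orbits as $c\to0$. Lemma 5.2(i), with $g=\log(\deg/\iota)$, gives $c>0$ and an accessible $x_0\in J$ such that
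$$\sum_ne^{-nh^{\rm sep}(\mu)}\sum_{c\text{-regular paths}}\Delta_n/\Theta_n=\infty.\tag{6.1}$$

Take $b$ from Definition 6.2, and put $U=B(b)$. Choose $b'\in U\setminus\{b\}$ such that $U'=B(b')$ has a Julia point in its interior. Choose $n_0$ with $R^j(U')\supseteq J$ for all $j\ge n_0$.

Suppose that a lift has $b_j\in U'$ and $x_j\notin U$. Then it shares a length at least $\rho(b,b')$ with $[x_j,b']$. By Lemma 3.2, the proportion of such lifts is at most $\rho(x_0,b)/(\rho(b,b')\Delta_j)$. So we can choose $n_1\ge n_0$ such that, along each $c$-regular path, at least a quarter of the lifts are good and satisfy
$$b_j\in U'\ \Longrightarrow\ x_j\in U\qquad(n_1\le j\le n).\tag{6.2}$$
We also require $e^{2\alpha n_1}>c^{-2}$.

Let $\mathcal G_n$ be the set of discs $B(b_n)$ given by these lifts. The point $b_n$ is the endpoint of $\deg_{R^n}(b_n)\le\Theta_n$ lifts in all. Hence (6.1) gives
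$$\sum_ne^{-nh^{\rm sep}(\mu)}\,\#\mathcal G_n=\infty.\tag{6.3}$$

Let $X_{N,n}$ be the set of $z\in X_N$ that lie in a disc of $\mathcal G_n$ and satisfy $R^n(z)\in U'$. The connected set $R^{n_0}(U')$ contains the convex hull of $J$. So each point of $X_{N-n-n_0}$ has an $R^{n_0}$-preimage in $U'$, which in turn has an $R^n$-preimage in each disc of $\mathcal G_n$. Therefore
$$\#X_{N,n}\ge\#\mathcal G_n\cdot\#X_{N-n-n_0}.$$

*Claim.* If $n\ge n_1$ and $j\ge n_1$, then $X_{N,n}\cap X_{N,n+j}=\emptyset$.

Suppose that $z$ lies in both sets. Let $[x_i,b_i]$, $i\le n+j$, and $[\tilde x_i,\tilde b_i]$, $i\le n$, be the corresponding lifts. The discs $B(b_j)$ and $U'$ both contain $R^n(z)$, so they are nested. The inclusion $U'\subseteq B(b_j)$ would give $x_0\in R^j(U')\subseteq U$, which is false. Hence $b_j\in U'$, and $[x_j,b_j]\subseteq U$ by (6.2).

For $1\le i\le n$, the set $[x_{j+i},b_{j+i}]\cup B(b_{j+i})$ is thus a connected subset of $R^{-i}(U)$ containing $R^{n-i}(z)$. It lies in the component $B(\tilde b_i)$. Consequently $\deg(x_{j+i})\le\iota(\tilde x_i)$. Multiplying these inequalities gives
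$$c\,e^{(\beta+3\alpha)n}\le c^{-1}e^{(\beta+\alpha)n},$$
contrary to the choice of $n_1$. This proves the claim.

So each point belongs to at most $n_1$ of the sets $X_{N,n}$ with $n\geq n_1$. For $N\ge n_2+n_0$, it follows that
$$\#X_N\ge\frac1{n_1}\sum_{n=n_1}^{n_2}\#\mathcal G_n\cdot\#X_{N-n-n_0}.$$
By (6.3), we can choose $n_2$ and $v>h^{\rm sep}(\mu)$ with $\sum_{n=n_1}^{n_2}\#\mathcal G_n\,e^{-(n+n_0)v}\ge n_1$. By induction, $e^{-Nv}\#X_N$ is bounded away from zero. Lemma 6.1 gives $h\ge v$. ∎

### 6.3. Existence of accessible points

**Lemma 6.4.** *Given a path in $\mathbb H$ and $b\in\mathbb H\setminus\{x_0\}$, let $\lambda_j$ be the length of $[x_0,b]\cap\bigcup_{e\in E}R^j([x_j,e])$. Put $\eta=(8C_0\#E)^{-1}$. If*
$$\sum_{j=1}^n\lambda_j\Theta_j/\Delta_j\le\eta\,\rho(x_0,b),$$
*then at least half of the lifts of $[x_0,b]$ along the path are good.*

*Proof.* Put $\ell_j=\rho(x_j,b_j)$ and $\omega_j=\omega(x_j,b_j)$. By Lemma 3.2 and Markov's inequality, at least half of the lifts satisfy $C_0\sum_j\Theta_j\omega_j\le\ell_0/4$. Lemma 3.1(ii) gives $\ell_{j-1}\le\iota(x_j)\ell_j+C_0\omega_j$. So these lifts satisfy $\Theta_j\ell_j\ge3\ell_0/4>C_0\Theta_j\omega_j$ for every $j$. Apply Lemma 3.1(iii). ∎

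Along a $c$-regular path we have
$$\Theta_j/\Delta_j\le c^{-2}e^{-2\alpha j}.\tag{6.4}$$

**Proposition 6.5.** *Under Assumption (2), every $x_0\in J\cap\mathbb H$ is accessible.*

*Proof.* Choose $j_0$ with $\sum_{j>j_0}c^{-2}e^{-2\alpha j}\le\eta/2$. Let $Y$ be the union of the sets $R^j([x,e])$ with $j\le j_0$, $x\in R^{-j}(x_0)$ and $e\in E$. This set is compact and contains only finitely many classical points. Classical points are dense in $J$ by (P3), so we can choose a classical $y\in J\setminus Y$.

The set $[x_0,y]\cap Y$ has finite length. Hence, for $b\in[x_0,y)$ close enough to $y$, the terms with $j\le j_0$ in Lemma 6.4 add up to at most $\eta\rho(x_0,b)/2$. The other terms satisfy the same bound by (6.4). For such $b$ we also have $y\in B(b)$ and $x_0\notin B(b)$. ∎

**Proposition 6.6.** *Under Assumption (3), suppose that, for a set of $x$ of positive $\mu$-measure, $x$ is a limit of points $y\in J$ with $\deg(y)<\deg(x)$. Then the accessible points do not form a null set.*

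*Proof.* Take $E$ algebraic, and let $L$ be a finite extension of $\mathbb Q_p$ containing the coefficients of $R$ and the finite points of $E$. Let $\mathcal T$ be the convex hull of $\mathbb P^1(L)$. It is closed, each of its points has only finitely many directions meeting it, and the components of its complement are free discs.

On a thin annulus $r'<|z-a|<r$ with $a\in L$, the map $R$ has a Laurent expansion with coefficients $\beta_k\in L$. Hence $R(\zeta(a,r))=\zeta(\beta_0,|\beta_k|r^k)$ for some $k\ne0$. So $\mathcal T$ is forward invariant. For each $N$, so is the set of *vertices* $\zeta(a,r)$ with $a\in L$ and $r^N\in|L^*|$. The vertices cut $\mathcal T\cap\mathbb H$ into open *edges*.

Between vertices with $N=1$, each $c_k$ is affine, with bounded integer slope and with values in $\log|L^*|$ at the ends. We can therefore fix $N$ so that $\max_kc_k$ is affine on each edge. Then on each edge the $a_k$ are affine, $\iota$ and $\deg$ are constant, and $R$ is injective.

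For $y\notin\mathcal T$, call the nearest point of $\mathcal T$ the *foot* of $y$. By ergodicity, there are three cases.

*Case 1: $\mu(\mathcal T)=0$.* Take $x_0\notin\mathcal T$ as in the hypothesis. Its component of $\mathsf P\setminus\mathcal T$ contains some $y\in J$ with $\deg(y)<\deg(x_0)$, so $\operatorname{diam}y<\operatorname{diam}x_0$. Choose $b$ with $y\in B(b)$ and $\operatorname{diam}y<\operatorname{diam}b<\operatorname{diam}x_0$.

Every lift of $[x_0,b]$ avoids $\mathcal T$, so it lies in a free disc. By induction, $\operatorname{diam}b_j<\operatorname{diam}x_j$. By (3.2), every lift is good.

*Case 2: $\mu(\mathcal T)=1$ and $\mu$ has no atoms.* For almost every $x_0$, all points of admissible paths lie on edges. Take such an $x_0$ as in the hypothesis. Since $\deg$ is constant on its edge, there is $y\in J\setminus\mathcal T$ whose foot lies on that edge. Choose $b$ strictly between $y$ and its foot.

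The edge of $x_j$ maps over the edge of $x_{j-1}$, with degree $\deg(x_j)$. So every lift follows the edge of $x_j$ and then enters a free disc whose boundary is on that edge. Since $\iota$ is constant on the edge, every lift is good.

*Case 3: $\mu$ is carried by a cycle in $\mathcal T$.* Let $\xi$ be a point of the cycle. For $y\in J\setminus\mathcal T$, let $u$ be the distance from $\xi$ to the foot of $y$, and $\ell$ the distance from the foot to $y$. In Lemma 6.4 with $x_0=\xi$ and $b$ near $y$, we have $\lambda_j\le u$. By (6.4), it suffices to find a point $\xi$ of the cycle for which $\ell/u$ takes arbitrarily large values, the value $\infty$ being allowed.

We may thus assume that, at each point of the cycle, all directions meeting $J$ also meet $\mathcal T$. There are then finitely many of them, and preimages of such directions again meet $J$. Counting around the cycle shows that $R$ permutes them, and that each is the only preimage of its image at the given point of the cycle. So at each point of the cycle, $\deg$ on the initial segments of these directions equals the degree at that point.

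Let $\xi$ be as in the hypothesis, and put $D=\deg(\xi)$. There are points $y\in J\setminus\mathcal T$ in a fixed direction at $\xi$, with $u\to0$ and with a fixed degree $k<D$. At the foot, $a_k=a_k(\xi)+\theta u$ for a constant $\theta$. The concave function $f$ at the foot has slope at most $D$, and slope $k$ just before $\ell$. Hence
$$a_k(\xi)+\theta u+k\ell<D\ell.$$
If $a_k(\xi)>0$, then $\ell/u\to\infty$, as required.

Otherwise, fix one such $y$ with $u$ small. Its ratio $\varrho=\ell/u$ exceeds $\varrho_*=\theta/(D-k)$. Lift $[\xi,y]$ repeatedly along the cycle. At each step $u$ is divided by the degree at the point of the cycle, and $\ell$ is divided by at most that number. So the ratio never decreases. At each step that returns to the original direction, (3.1) shows that the new ratio $\varrho'$ satisfies $D\varrho\le\theta+k\varrho'$, that is,
$$\varrho'-\varrho_*\ge\tfrac Dk(\varrho-\varrho_*).$$
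The ratio therefore tends to infinity. ∎

## 7. Entropy at infinite depth

Throughout this section we assume (1) and (2).

### 7.1. A modified Lyapunov exponent

Critical points in $J\cap\mathbb P^1(K)$ are not periodic, so the local degrees of iterates at classical Julia points are bounded. For classical $a\in J$, let $m(a)$ be the least $k$ such that infinitely many points $z$ satisfy $R^n(z)=a$ and $\deg_{R^n}(z)=k$ for some $n$. Put $m=1$ at the other classical points. Then
$$m(R(z))\le\deg(z)\,m(z).\tag{7.1}$$

The set $\Sigma=\{m>1\}$ is finite. Indeed, given finitely many points of $\Sigma$, the set $Z$ of their iterated preimages of local degree one, including the points themselves, is finite. Every point of $R^{-1}(Z)\setminus Z$ is critical. The Riemann–Hurwitz formula gives $d\,\#Z\le\#Z+2(2d-2)$, so $\#Z\le4$.

Following [MS00], put
$$\varphi=-\sum_{a\in\Sigma}\Big(1-\frac1{m(a)}\Big)\log\kappa(\cdot,a),\qquad w=\log\|R'\|+\varphi\circ R-\varphi.$$
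Near a classical point $z$,
$$w=\Big(\frac{\deg(z)}{m(R(z))}-\frac1{m(z)}\Big)\log\kappa(\cdot,z)+\text{constant}.\tag{7.2}$$
By (7.1), $e^w$ extends continuously to $\mathsf P$. It vanishes exactly at the classical points where (7.1) is strict.

Enlarge $E$ to contain $0$, $R^{-1}(0)$, $\Sigma$ and $R^{-1}(\Sigma)$. Then $w$ is Lipschitz on $\mathbb H$ and constant on free discs. So, for a constant $C$,
$$|w(y)-w(x)|\le C\omega(x,y)\qquad(x\in\mathbb H).\tag{7.3}$$

Define $\tau=t-\varphi$ on $\mathbb H$, and $\tau=\infty$ at classical points. Then $c\,t-C\le\tau\le t$ for some $c,C>0$. The formula $\log\operatorname{diam}R=c_1+a_1$ gives
$$\tau-\tau\circ R=w+a_1\quad\text{on }\mathbb H.\tag{7.4}$$
Also $0\le a_1\le C_0\mathbf 1_{\{\deg>1\}}$, by Lemma 3.1.

**Lemma 7.1.** *Let $U$ be an open set meeting $J$. From each $y\in J$ there is a path ending in $U$ whose length is bounded above, and whose $w$-sum is bounded below, uniformly in $y$.*

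*Proof.* By (P1) and compactness, it suffices to find for each $y$ one path ending in $U$ along which $w$ is finite. For $y\in\mathbb H$ this follows from (P3).

Let $y$ be classical, and choose $N$ with $R^N(U)\supseteq J$. There is $z$ with $R^n(z)=y$ and $\deg_{R^n}(z)=m(y)$ that is not the image of a critical point or of a point of $\Sigma$ under $R^j$ for any $j\le N$. Choose $z'\in U$ with $R^N(z')=z$. Then $m(z')=1$ and $\deg_{R^{n+N}}(z')=m(y)$. So (7.1) is an equality at each step from $z'$ to $y$. ∎

We use the following consequence of Taylor's formula in spherical coordinates. There are $r_0,C>0$ such that, for classical $z$ and $r\le r_0$, the map $R$ has Lipschitz constant at most $\max\{\|R'(z)\|,Cr\}$ on the disc of radius $r$ about $z$. It is a similarity of ratio $\|R'(z)\|$ there when $Cr<\|R'(z)\|$.

**Lemma 7.2.** *Let $\mu\in\mathcal M$ be ergodic.*

(i) *If $\mu$ is carried by classical points, then $\deg=1$ almost everywhere, $\chi=\int\log\|R'\|\,d\mu\ge0$, and $\int w\,d\mu$ is a positive multiple of $\chi$.*

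(ii) *If $\mu$ is carried by $\mathbb H$, then $\int w\,d\mu=-\int a_1\,d\mu\le0$.*

(iii) *If $\int w\,d\mu\ge0$, then either $h^*(\mu)=h_\mu$ or $h^*(\mu)<h$.*

*Proof.* (i) Classical critical points in $J$ are not periodic, so they have measure zero. If $\chi<0$, then $\int\log\max\{\|R'\|,\eta'\}\,d\mu<0$ for some $\eta'>0$. By the ergodic theorem and the Lipschitz bound, a small disc about a typical point then has uniformly small iterates. This contradicts (P3).

If $\mu(\Sigma)=0$, then $\int w\,d\mu=\chi$. Otherwise $\mu$ is carried by a cycle, on which $m$ is constant by (7.1), and the definition of $w$ gives $\int w\,d\mu=\chi/m$.

(ii) This follows from (7.4).

(iii) If $\deg=1$ almost everywhere, then $h^*(\mu)=h_\mu$. Otherwise $\mu$ is carried by $\mathbb H$, and $\iota=1$ almost everywhere by (ii). Then $h^*(\mu)=h^{\rm sep}(\mu)<h$ by Propositions 6.3 and 6.5. ∎

### 7.2. Equilibrium states with opposite exponents

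**Lemma 7.3.** *Let $x_0\in\mathbb H$ and $c,\alpha>0$. There are an open disc $U$ meeting $J$ and a constant $C$ with the following property. Let $y\in U$ be classical, and let $(x_0,\dots,x_n)$ be a path with $\Delta_j\ge ce^{\alpha j}$ for all $j$. Then at least half of the lifts of $[x_0,y]$ along this path have endpoints $y_j$ satisfying $\sum_{j=1}^n|w(y_j)-w(x_j)|\le C$.*

*Proof.* Put $C_1=2C_0+d$. Choose $j_0$ with $C_1\#E\sum_{j>j_0}j^3c^{-1}e^{-\alpha j}\le1/2$. Define $Y$ as in the proof of Proposition 6.5, and choose an open disc $U$ that meets $J$ and avoids $Y\cup\{x_0\}$. Put $\ell_*=\max\{1,\rho(x_0,\partial U)\}$ and $\omega_j=\omega(x_j,y_j)$. Lifting does not increase lengths, so $\omega_j\le\ell_*$ for $j\le j_0$.

Say that a lift *fails at $j>j_0$* if $j$ is the first such index with $\omega_j>\ell_*/j^2$. For such a lift, consider the part lying over the initial segment of $[x_0,y]$ of length $C_1j\ell_*$. By Lemma 3.1(ii) and (iv), each of the first $j-1$ steps shortens this part by at most $C_0(1+\ell_*)$. So it still has length at least $\ell_*$ at level $j$. It therefore shares a length at least $\ell_*/j^2$ with some $[x_j,e]$.

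By Lemma 3.2, applied to that initial segment, the proportion of lifts failing at $j$ is at most $C_1\#E\,j^3/\Delta_j$. Thus at least half of the lifts never fail. They satisfy $\sum_j\omega_j\le(j_0+2)\ell_*$, and (7.3) finishes the proof. ∎

**Proposition 7.4.** *Let $s>0$ and $P=\sup_{\mu\in\mathcal M}\big(h^*(\mu)+s\int w\,d\mu\big)$. This supremum is not attained by two ergodic measures $\mu_+$ and $\mu_-$ with $\int w\,d\mu_+>0>\int w\,d\mu_-$.*

*Proof.* Define an operator on $C(J)$ and, for $\varepsilon>0$, a function $\Psi_N\ge1$ by
$$\mathcal Lf(x)=\sum_{R(y)=x}\deg(y)e^{sw(y)}f(y),\qquad\Psi_N=\sum_{n=0}^Ne^{-n(P+\varepsilon)}\mathcal L^n1.$$

*Step 1: an upper bound.* We show that
$$\min_J\Psi_N\le(1-e^{-\varepsilon})^{-1}.\tag{7.5}$$
Write $\Psi=\Psi_N$, and assume $\psi=\min\Psi>1$. Then $\mathcal L\Psi\ge e^{P+\varepsilon}(1-1/\psi)\Psi$. The Markov operator $f\mapsto\mathcal L(\Psi f)/\mathcal L\Psi$ preserves $C(J)$, so it has a stationary measure $\mu$. This measure is invariant, and $\pi_\mu=\deg\cdot e^{sw}\Psi/(\mathcal L\Psi\circ R)$. By Theorem 1.2,
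$$P\ge h^*(\mu)+s\int w\,d\mu=\int\log\frac{\mathcal L\Psi}{\Psi}\,d\mu\ge P+\varepsilon+\log(1-1/\psi).$$
This proves (7.5).

Now suppose that $\mu_+$ and $\mu_-$ exist. Below, $c,\alpha,C$ are positive constants independent of $\varepsilon$.

*Step 2: paths following $\mu_+$.* By Lemma 7.2, $\mu_+$ is carried by classical points and has positive exponent. Both $\log\|R'\|$ and $w$ are integrable. By (7.2), $w$ is constant on the disc of radius $ce^{Cw(z)}$ about a classical point $z$.

Along almost every backward orbit, $\|(R^j)'(x_j)\|$ grows exponentially, while $\log\|R'(x_j)\|$ and $w(x_j)$ are $o(j)$. So a small disc about $x_0$ pulls back along the orbit by similarities, and $w$ is constant on each pull-back. We can thus choose a set $A$ of positive measure on which this holds for one open disc $U_+$ meeting $J$, and on which $\sum_{i=0}^{m-1}w(x_{-i})\ge\alpha m-C$ for all $m$.

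Apply Lemma 5.2(ii) with $g=sw$. For each small $\varepsilon$ we obtain a finite family of distinct inverse branches on $U_+$ such that
$$\sum e^{-n(P+\varepsilon)}e^{sS_nw}\ge c/\varepsilon.\tag{7.6}$$
Along each branch, the last $m$ values of $w$ add up to at least $\alpha m-C$.

*Step 3: paths following $\mu_-$.* By Lemma 7.2, $\mu_-$ is carried by $\mathbb H$ and $\int\log\deg\,d\mu_->0$. Apply Lemma 5.2(i) with $g=\log\deg+sw$. We obtain $x_0\in\mathbb H$ and a family of paths from $x_0$, with $\Delta_j\ge ce^{\alpha j}$ and $S_jw\le C-\alpha j$, such that $\sum e^{-nP}\Delta_ne^{sS_nw}=\infty$.

Let $U_-$ be the disc given by Lemma 7.3. Fix any $M>0$. For all small $\varepsilon$, each classical $y\in U_-$ then has a family of paths, of length bounded independently of $y$, satisfying $S_jw\le C-\alpha j$ and
$$\sum e^{-n(P+\varepsilon)}\deg_{R^n}(y_n)\,e^{sS_nw}\ge M.\tag{7.7}$$
The constant $C$ does not depend on $M$.

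*Step 4: concatenation.* Start at any classical $y\in J$. Follow a chosen path to $U_+$ from Lemma 7.1, then a branch from (7.6), then a chosen path to $U_-$, and finally a path from (7.7). Let $m^*$ be the time at which the branch from (7.6) ends. Along the whole path,
$$S_mw\le S_{m^*}w+C-\alpha|m-m^*|\quad\text{for all }m.$$
So the path determines $m^*$ up to a bounded error, and each path is produced a bounded number of times. Hence $\Psi_N(y)\ge cM/\varepsilon$ for some $N$ independent of $y$, where $c$ does not depend on $M$. Classical points are dense in $J$, so this contradicts (7.5) when $M$ is large. ∎

**Proposition 7.5.** *If $\mu\in\mathcal M$ and $\int w\,d\mu\ge0$, then $h^*(\mu)\le h$. Equality implies $h_\mu=h$.*

*Proof.* By upper semi-continuity, $h^*$ attains a maximum $V$ on the set $\{\int w\ge0\}$. By Lemma 7.2(iii), it suffices to show that almost every ergodic component of a maximizer $\mu$ has $\int w\ge0$.

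Suppose not. Then each sign of $\int w$ occurs on a set of components of positive measure. In particular, some invariant measure has $\int w>0$. Both $h^*$ and $\int w$ are affine, so separation of convex sets in the plane gives $s\ge0$ with
$$h^*(\mu')+s\int w\,d\mu'\le V$$
for all $\mu'\in\mathcal M$ with $\int w\,d\mu'$ finite. Equality holds for $\mu$, hence for almost every ergodic component of $\mu$.

If $s>0$, this contradicts Proposition 7.4. If $s=0$, taking $\mu'=\mu_{\rm eq}$ gives $V=\log d$. Then $\mu=\mu_{\rm eq}$ by Corollary 5.1, so $\mu$ is ergodic, again a contradiction. ∎

## 8. Existence of measures of maximal entropy

*Proof of Theorem 1.1.* By Section 4 we may assume (1), together with (2) or (3). Under (3), put $\tau=t$ and $\varphi=0$.

Push $\mu_k$ forward by the map
$$y\mapsto\big(R^i(y),\ \tau(R^i(y)),\ \deg(R^i(y))\big)_{i\ge0}.$$
Its target is the compact space of sequences in $J\times[\inf\tau,\infty]\times\{1,\dots,d\}$. After passing to a subsequence, the images $\nu_k$ converge to a shift-invariant measure $\nu$ that projects to $\mu$.

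Write the first two terms of a sequence as $(x,u,\delta)$ and $(R(x),u',\delta')$. For $\nu$-almost every sequence there are points $y_l\in J$ with
$$y_l\to x,\qquad\tau(y_l)\to u,\qquad\tau(R(y_l))\to u',\qquad\deg(y_l)=\delta.$$
In particular $\delta\le\deg(x)$. If $x\in\mathbb H$, then weak convergence forces the length of $[x,y_l]\cap[x,z]$ to tend to zero for each fixed $z$. Hence $\omega(x,y_l)\to0$.

For a shift-invariant probability measure $\nu'$ with projection $\mu'$, put
$$V(\nu')=h^*(\mu')-\int\log\delta\,d\nu'.$$
This functional respects ergodic decompositions. Corollary 5.1 gives
$$V(\nu)\ge\lim_kh_{\mu_k}=h.\tag{8.1}$$

Under (3), $u$ is bounded. Under (2), we have $u\le u'+C$ by (7.4), so the set $\{u=\infty\}$ is invariant modulo $\nu$. We treat its complement first.

*Step 1: finite depth.* If $u<\infty$, then $x\in\mathbb H$. Put $\ell=u-\tau(x)$ and $\ell'=u'-\tau(R(x))$. Since $\varphi$ is continuous at $x$ and $R(x)$, we have $\rho(x,y_l)\to\ell$ and $\rho(R(x),R(y_l))\to\ell'$. Lemma 3.1(ii) gives $\ell'=f_x(\ell)\ge\ell$.

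By invariance, $\ell'=\ell$ almost everywhere. Hence either $\iota(x)=1$ or $\ell=0$. In the second case, Lemma 3.1(i) gives $\delta\ge\iota(y_l)\ge\iota(x)$ for large $l$. So $\delta\ge\iota(x)$ in both cases.

Let $\nu'$ be an ergodic component of $\nu$ with $u<\infty$, and let $\mu'$ be its projection. If $\delta=\deg(x)$ almost everywhere, then $V(\nu')=h_{\mu'}$. Otherwise $\iota(x)\le\delta<\deg(x)$ on a set of positive measure. Then Proposition 6.5 or Proposition 6.6 applies to $\mu'$, and Proposition 6.3 gives
$$V(\nu')\le h^{\rm sep}(\mu')<h.$$
Thus $V(\nu')\le h$, with equality only if $h_{\mu'}=h$.

*Step 2: infinite depth.* Suppose that $\nu\{u=\infty\}>0$, so that (2) holds. Let $\nu_\infty$ be the normalized restriction of $\nu$ to this set, and $\mu_\infty$ its projection.

We have $\delta=1$ almost everywhere for $\nu_\infty$. For $x\in\mathbb H$ this follows from Lemma 3.1(iv). For classical $x$ it follows from (P1), since the critical points have measure zero.

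We claim that $\int w\,d\mu_\infty\ge0$. Choose $C$ with $w+a_1\le C$ on $\mathbb H$. For $T>0$, put $\Omega_T=\{u\ge T,\ u'\ge T\}$. On $\mathbb H$, equation (7.4) gives
$$(\tau-T)_+-(\tau\circ R-T)_+\le\big(w+C_0\mathbf 1_{\{\delta>1\}}\big)\mathbf 1_{\Omega_T}+C\,\mathbf 1_{\{T\le u\le T+C\}}.$$
The left side has integral zero for the part of $\mu_k$ carried by $\mathbb H$. The classical part of $\mu_k$ has $\int w\ge0$ by Lemma 7.2(i). So, for each $M>0$,
$$0\le\int_{\Omega_T}\big(\max\{w,-M\}+C_0\mathbf 1_{\{\delta>1\}}\big)\,d\nu_k+C\,\nu_k\{T\le u\le T+C\}.$$
Choose $T$ with $\nu\{u=T\}=0$, and let $k\to\infty$. Then let $T\to\infty$, and finally $M\to\infty$. This proves the claim.

By Proposition 7.5, $V(\nu_\infty)=h^*(\mu_\infty)\le h$, with equality only if $h_{\mu_\infty}=h$.

*Conclusion.* By (8.1), equality holds in Step 2 and for almost every component in Step 1. Hence $h_\mu=h$. The variational principle and the compactness of $\mathcal M$ provide a convergent maximizing sequence, so such a measure $\mu$ exists. Almost every ergodic component of $\mu$ has entropy $h$. ∎
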